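\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{slogan}[theorem]{Slogan}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\newcommand{\Orb}{\mathrm{Orb}_{\Lambda}(X_{D,r})}
\newcommand{\Log}{\mathrm{Log}_{\Lambda}(X|D)}
\newcommand{\K}{\mathrm{K}_{\Lambda}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
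\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fO}{\mathfrak{O}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\vir}{\mathrm{vir}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{An exact comparison of logarithmic and twisted maps in all genera}
\author{Claude}
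\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare logarithmic and twisted stable maps in arbitrary genus, at a single value of the rooting parameter. The space of twisted maps to a root stack carries a determinant line bundle $\Theta$ with a canonical section $\sigma$. For a smooth pair, we prove that the orbifold virtual structure sheaf, twisted by a suitable power of $\Theta$, has the same pushforward as the logarithmic one. This extends the Abramovich--Cadman--Wise correspondence to all genera with no constant term to extract, and answers a question of Tseng in quantum $K$-theory. For an arbitrary simple normal crossings pair, we prove that the coherent cohomology of the derived space of logarithmic maps is the image of a power of $\sigma$ on that of the derived space of twisted maps. This recovers the logarithmic Gromov--Witten cycle in any genus from one root stack, without blowing up.
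\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Introduction}

Let $X$ be a smooth complex projective variety and $D=D_1+\cdots+D_m$ a simple normal crossings divisor with each $D_j$ smooth. We are interested in genus $g$ curves in $X$ which meet $D_j$ at marked points $p_i$ with prescribed orders $c_{ij}\geq 0$. The space of such curves has two standard compactifications.
\begin{itemize}
\item \textbf{Logarithmic maps.} The space $\Log$ of \cite{GS13,Che14,AC14} is the one which appears in degeneration formulas and in mirror constructions.
\item \textbf{Twisted maps.} The space $\Orb$ of \cite{AV02,Cad07} has as target the stack $X_{D,r}$ obtained by taking an $r$th root of each $D_j$. It belongs to the absolute Gromov--Witten theory of a smooth orbifold.
\end{itemize}
For $D$ smooth, $g=0$ and $r$ large, the two give the same invariants \cite{ACW17}. Equality fails when either of the first two hypotheses is dropped. In positive genus and for smooth $D$, the orbifold invariants are polynomials in $r$, and the logarithmic invariants are their constant terms \cite{TY20}. Crumplin \cite{Cru25} traced the dependence on $r$ to extra irreducible components of the universal space of twisted maps, which are built from Jacobians of subcurves lying in $D$. For singular $D$ the theories differ already in genus $0$ \cite{NR22}, where they agree after blowing up the target \cite{BNR22}. We address three questions left by these results.

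\begin{question}\label{q1}
Can the extra components be removed at one fixed value of $r$, so that the comparison for smooth pairs is an equality in every genus?
\end{question}

\begin{question}[Tseng \cite{Tse23}]\label{q2}
Is there a relative/orbifold correspondence in higher genus quantum $K$-theory?
\end{question}

\begin{question}[see \cite{TY23,BNR22}]\label{q3}
For a simple normal crossings pair and arbitrary genus, how is the logarithmic theory recovered from twisted maps?
\end{question}

Our answers come from working with structure sheaves in place of cycles.

\begin{slogan}
There is a line bundle $\Theta$ on the space of twisted maps, with a section $\sigma$, such that:
\begin{enumerate}
\item A power of $\sigma$ \emph{independent of $r$} annihilates the difference between the universal derived space of twisted maps and the normalisation of its main component.
\item On the main component $\sigma$ vanishes to order $O(1/r)$. For $k\ll r$, a twist by $\Theta^k$ is therefore invisible on the space of logarithmic maps.
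\item If $D$ is smooth, the difference in (1) is supported at maps with large automorphism groups. For $0\ll k\ll r$ its twist by $\Theta^k$ has no invariants.
\end{enumerate}
\end{slogan}

\subsection{Main results}

Fix contact data $\Lambda=(g,n,\beta,(c_{ij}))$. Let $\K$ be the space of ordinary stable maps to $X$ on which the equation of $D_j$ vanishes to order at least $c_{ij}$ at $p_i$. It carries the cotangent lines and the evaluation maps to the strata of $D$, and there are forgetful maps
$$\Orb\xrightarrow{\ \epsilon\ }\K\xleftarrow{\ \rho\ }\Log .$$
All three spaces are given their natural derived structures, recalled in Section \ref{setup}.

On the universal curve fix a sufficiently large power $F$ of $\omega_\pi(\sum p_i)\otimes f^*H^{3}$, with $H$ ample on $X$, and put $b=g-1+\deg F$. Let $\cL_j$ be the $r$th root of $f^*\cO(D_j)$ on the universal twisted curve. Its tautological section induces a map $R^1\pi_*F^{-1}\to R^1\pi_*(\cL_j\otimes F^{-1})$ of vector bundles of rank $b$. The product of the determinants of these maps is a section $\sigma$ of
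$$\Theta:=\bigotimes_{j=1}^m\Big(\det R^1\pi_*(\cL_j\otimes F^{-1})\otimes(\det R^1\pi_*F^{-1})^{-1}\Big).$$
A twist by such a determinant is a level structure in the sense of Ruan--Zhang \cite{RZ18}, here with the dualising sheaf included. The constants $k_0$ and $c$ below depend only on $(X|D)$, $\Lambda$ and $F$. No divisibility is required of $r$.

\begin{maintheorem}[= Theorem \ref{smooth theorem} + Corollary \ref{virtual smooth}]\label{A}
Let $D$ be smooth and $g$ arbitrary. For $k\geq k_0$ and $r>ck$ there is a canonical isomorphism
$$R\epsilon_*\Theta^k\cong\rho_*\cO_{\Log}$$
in the derived category of $\K$. In particular
$$\epsilon_*\big(\cO^{\vir}_{\Orb}\otimes\Theta^k\big)=\rho_*\cO^{\vir}_{\Log},$$
so the logarithmic quantum $K$-invariants of $(X|D)$ equal the level $k$ quantum $K$-invariants of $X_{D,r}$.
\end{maintheorem}

For singular $D$, no choice of line bundle gives such an isomorphism in general (Example \ref{two lines}). The logarithmic theory is nevertheless a summand of the orbifold one, and $\sigma$ picks it out.

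\begin{maintheorem}[= Theorem \ref{snc theorem}]\label{B}
Let $(X|D)$ be any simple normal crossings pair and $g$ arbitrary. Put $\nu=2mb+4$. For $k\geq\nu$ and $r>ck$, the complex $\rho_*\cO_{\Log}$ is a direct summand of $R\epsilon_*\Theta^k$. For every perfect complex $\cE$ on $\K$ and every $i$,
$$H^i(\Log,\cE)\cong\im\Big(H^i(\Orb,\cE\otimes\Theta^k)\xrightarrow{\ \sigma^\nu\ }H^i(\Orb,\cE\otimes\Theta^{k+\nu})\Big).$$
\end{maintheorem}

This also determines the usual logarithmic invariants. Write $\cH^i$ for the cohomology sheaves of the structure sheaf of $\Orb$.

\begin{maintheorem}[= Corollary \ref{virtual snc}]\label{C}
In the setting of Theorem \ref{B},
$$\rho_*\cO^{\vir}_{\Log}=\sum_i(-1)^i\Big[\epsilon_*\im\big(\sigma^\nu:\cH^i\otimes\Theta^k\to\cH^i\otimes\Theta^{k+\nu}\big)\Big].$$
The Riemann--Roch transform of this class is $\rho_*[\Log]^{\vir}$ plus terms of lower dimension.
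\end{maintheorem}

Section \ref{setup} sets up the moduli spaces. Theorem \ref{B} is proved in Section \ref{main component}, and is an input to the proof of Theorem \ref{A} in Section \ref{smooth pairs}. Section \ref{virtual classes} passes to virtual classes. We end with two examples, one of which is Maulik's.

\subsection{History of comparison results and future directions}

The closest earlier results, and the sources of our techniques, are as follows.
\begin{itemize}
\item The reduction to a universal target is from \cite{ACW17}. Tseng \cite{Tse23} adapted that argument to $K$-theory in genus $0$, where no twist is needed.
\item Crumplin \cite{Cru25} classifies the components of the universal space for a smooth pair, and recovers the polynomiality of \cite{TY20} in genus $1$. Wang \cite{Wan26} builds on this to treat negative contacts in genus $1$. The classification motivated the present paper, although our proofs do not use it.
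\item Chiodo--Holmes \cite{CH24} study the double ramification locus inside a space of $r$th roots. A $K$-theoretic degeneracy locus formula for it is proved in \cite{ACH26}.
\item Maulik--Ranganathan \cite{MR25} show by degeneration that logarithmic Gromov--Witten classes in cohomology are determined by the absolute theories of all strata. Theorem \ref{B} compares two moduli spaces with the same discrete data, at the level of sheaves.
\item The idea of removing strata through the weights of a determinant line bundle comes from the quantisation theorem and gauge theory \cite{Tel00,FTT16}. Here finite groups of ghost automorphisms play the role of one-parameter subgroups, so the level is bounded above as well as below.
\item Lemma \ref{algebra} combines the Jacobian theorem of Lipman--Sathaye \cite{LS81}, the Jacobian estimate of \cite[Section 4]{ELSV04}, and the use of the Skoda complex in \cite{LL07}.
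\end{itemize}

For singular $D$, Theorem \ref{B} computes logarithmic invariants through ranks of maps on orbifold cohomology groups. This is finer information than the numerical orbifold invariants. In particular we make no claim about \cite[Conjecture W]{BNR22}, which concerns constant terms in Chow theory. Our value of $k_0$ is explicit but very large, and it would be useful to know the smallest level which works. Negative contact orders are not treated.

\section{The universal spaces and the theta section}\label{setup}

\subsection{Contact data and the moduli spaces}

The contact data $\Lambda$ consists of the genus $g$, the number $n$ of markings, a curve class $\beta$, and integers $c_{ij}\geq0$ with $\sum_ic_{ij}=D_j\cdot\beta$. We allow $D_j$ to be disconnected, so that a smooth pair always has $m=1$. For $r>\max c_{ij}$, the space $\Orb$ parametrises representable twisted stable maps for which $\cL_j$ has age $c_{ij}/r$ at $p_i$. The marking gerbes are not trivialised. At a point with isotropy $\mu_t$ and local coordinate $x$, a line bundle has age $a/t\in[0,1)$ when its local sections are the series in the monomials $x^i$ with $i\equiv a \bmod t$.

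\begin{convention}
Spaces of ordinary and twisted maps are open substacks of derived mapping stacks over the smooth stacks $\fM$ and $\fM^{\mathrm{tw}}$ of prestable and twisted curves. Fibre products of these spaces, and functors between their derived categories, are derived. The classical truncation is denoted $(-)^{\cl}$. Properties such as properness refer to truncations.
\end{convention}

Let $\cA=[\mathbb A^1/\mathbb G_m]$. The divisors $D_j$ define a smooth map $X\to\cA^m$, and hence a map $\mathrm M(X)\to\fM(\cA^m)$ from stable maps to prestable maps. It is quasi-smooth, with relative tangent complex $R\pi_*f^*T_X(-\log D)$. We use three stacks over $\fM(\cA^m)$.
\begin{itemize}
\item $\fK'$ parametrises a marked curve $C$ with line bundles $M_j$ of total degree $0$ and sections $u_j$. It maps to $\fM(\cA^m)$ by tensoring $(M_j,u_j)$ with $\cO(\sum_ic_{ij}p_i)$ and its canonical section.
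\item $\fO'$ parametrises a marked curve $\cC$, twisted only at nodes, with line bundles $N_j$ of total degree $0$ and sections $s_j$. Each isotropy group must act faithfully on $\bigoplus N_j$ and trivially on every $N_j^r$. Descending $(N_j,s_j)^{\otimes r}$ to the coarse curve defines $\epsilon:\fO'\to\fK'$.
\item $\fL'$ is the classical stack of basic logarithmic maps to $\cA^m$ with contact orders $c_{ij}$. The $j$th section of such a map vanishes on $\sum_ic_{ij}p_i$, and removing this divisor defines $\rho:\fL'\to\fK'$.
\end{itemize}
We set
$$\K:=\mathrm M(X)\times_{\fM(\cA^m)}\fK',\qquad \Log:=\K\times_{\fK'}\fL'.$$
Since $X\to\cA^m$ is strict, the truncation of $\Log$ is the usual space of stable logarithmic maps. Its derived structure induces the usual obstruction theory relative to $\fL'$ \cite{AW18}.

\begin{lemma}\label{cartesian}
We have $\Orb=\K\times_{\fK'}\fO'$. Under this identification $\cL_j$ and $N_j$ have the same pushforward to the coarse curve.
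\end{lemma}

\begin{proof}
The root stack is the base change of $X$ along the flat $r$th power map $\cA^m\to\cA^m$, and mapping stacks preserve fibre products of targets. The derived pushforward of $\cO_\cC$ to the coarse curve is $\cO_C$. Hence $\cC$ and $C$ have the same derived space of maps to $X$, and maps $C\to\cA^m$ are open among maps $\cC\to\cA^m$. Thus $\Orb$ is the base change to $\mathrm M(X)$ of the stack of twisted curves with line bundles $\cL_j$ and sections, subject to the conditions on ages, representability and $r$th powers.

Now put $N_j=\cL_j(-\sum_i\frac{c_{ij}}{r}p_i)$. It has degree $0$ and age $0$ at the markings. The inclusion $N_j\to\cL_j$ becomes an isomorphism after pushing forward to the curve with untwisted markings. The twisting at the markings is a root construction determined by $\Lambda$ and $r$. So the stack just described is $\fO'$, compatibly with the maps to $\fM(\cA^m)$.
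\end{proof}

\subsection{Bounded universal spaces}

We take $F$ to be a large enough power that, on every fibre over $\mathrm M(X)$, it is very ample, has no $H^1$, and has degree at least $2$ on each component. Write $\delta=\deg F$, so $b=g-1+\delta$. Let $\fB$ be the stack of marked prestable curves with a line bundle $F$ of degree $\delta$ having these three properties. It is smooth over $\fM$ and of finite type.

Since $\K$ has finite type, we may fix $d\geq1$ such that on $\K$
\begin{equation}\label{degree bound}
|\deg (M_j|_{C'})|\leq d\quad\text{for all $j$ and all unions of components $C'\subseteq C$.}
\end{equation}
Let $\fP$ be the stack over $\fB$ of tuples $(M_j)$ of total degree $0$ satisfying \eqref{degree bound}, and $\fP_r$ the stack of their roots $(\cC,(N_j))$ as above. Both are smooth and of finite type. Define
$$\fO\xrightarrow{\ \epsilon\ }\fK\xleftarrow{\ \rho\ }\fL$$
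by pulling the primed stacks back to $\fB$ and imposing \eqref{degree bound}. The geometric maps $\epsilon$ and $\rho$ are the base changes of these along $\K\to\fK$. The stacks $\fK$ and $\fL$ do not depend on $r$. From now on we also assume $r>d$.

The locus in $\fK$ where the $u_j$ vanish nowhere is a copy of $\fB$. Let $\fB^\circ\subset\fB$ be the dense open substack of smooth curves.

\begin{lemma}\label{basic}
\begin{enumerate}
\item The stack $\fL$ is normal, and $\rho$ is representable and finite. It is an isomorphism over $\fB^\circ$, whose preimage is dense.
\item The map $\epsilon$ is proper, quasi-finite and of Deligne--Mumford type. Hence $\epsilon_*$ is $t$-exact and commutes with base change.
\end{enumerate}
\end{lemma}

\begin{proof}
The stack $\fL$ is logarithmically smooth \cite{AW18}. So it is normal, and the locus with trivial logarithmic structure is dense. That locus is $\fB^\circ$.

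Forgetting the logarithmic structure is representable and finite for projective targets \cite{Che14,AC14}, and the universal case follows by smooth descent. Indeed, given $C\to\cA^m$, write each line bundle as a difference of two very ample bundles without $H^1$. This lifts the map to a stable map to the total space of a sum of line bundles over a product of projective spaces. This total space, with its coordinate divisors, is open in a projective pair. The map from stable maps to $\fM(\cA^m)$ is smooth at the lift.

Over a scheme mapping to $\fK^{\cl}$, the stack $\fO^{\cl}$ parametrises twisted stable maps to the root stack of $(C,(M_j,u_j))$ which lift the identity of $C$. The first claim of (2) is therefore \cite[Theorem 1.4.1]{AV02}. Exactness follows because we are in characteristic $0$. For derived base change see \cite[Section 1.4]{DG13}.
\end{proof}

\subsection{The theta section}

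The line bundles $F^{-1}$ and $N_j\otimes F^{-1}$ have negative degree on every component. By Riemann--Roch for twisted curves \cite[Theorem 7.2.1]{AGV08},
$$W_0:=R^1\pi_*F^{-1},\qquad W_j:=R^1\pi_*(N_j\otimes F^{-1})$$
are vector bundles of rank $b$ on $\fP_r$, compatible with base change. On $\fO$ put
$$\Theta:=\bigotimes_{j=1}^m(\det W_j\otimes\det W_0^{-1}),\qquad\sigma_j:=\det(s_j:W_0\to W_j),\qquad\sigma:=\prod_j\sigma_j.$$
By Lemma \ref{cartesian} these pull back to the objects of the introduction.

\begin{lemma}\label{sigma}
\begin{enumerate}
\item The locus $\{\sigma\neq0\}\subset\fO^{\cl}$ is $\epsilon^{-1}(\fB)$, and it maps isomorphically to $\fB$.
\item Consider an object of $\fO$ over a local ring $T$. If $a\in T$ annihilates $\coker(s_j:\cO_\cC\to N_j)$, then $\sigma_j$ divides $a^b$.
\end{enumerate}
\end{lemma}

\begin{proof}
If no $s_j$ vanishes identically on a component, then the $s_j$ vanish nowhere, because the total degrees are $0$. On this locus $\sigma$ is invertible, the $N_j$ are trivialised, and $\cC=C$ by faithfulness.

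Suppose instead that $s_j$ vanishes on a component $E$. Let $\mathcal I\subset F^{-1}$ be the sheaf of sections vanishing on all other components. Then $\chi(\mathcal I)\leq1-\deg F|_E<0$, so $H^1(\mathcal I)\neq0$. This space injects into $H^1(F^{-1})$ and is killed by $s_j$. Hence $\sigma_j=0$, which proves (1).

Since $R^1\pi_*$ is right exact, in (2) the element $a$ annihilates $\coker(W_0\to W_j)$. So $a\cdot\mathrm{id}_{W_j}$ factors through $W_0\to W_j$, and we take determinants.
\end{proof}

\begin{construction}[Local equations]\label{chart}
By Bertini's theorem, $\fP$ is covered by smooth affine charts $B\to\fP$ on which $F\cong\cO(Z)$, where $Z=z_1+\cdots+z_\delta$ is a sum of disjoint sections in the smooth locus. The restriction sequence for $Z$ gives
$$R\pi_*N_j=[\pi_*(N_j|_Z)\to W_j].$$
Let $P$ be the total space of $\bigoplus_j\pi_*(N_j|_Z)$ over $\fP_r\times_\fP B$. It is a smooth Deligne--Mumford stack. The stack $\fO_B=\fO\times_\fP B$ is the derived zero locus in $P$ of a section $\mathbf f$ of the rank $mb$ bundle $W=\bigoplus_{j\geq1}W_j$.
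\end{construction}

The following observation makes our estimates uniform in $r$.

\begin{lemma}\label{jacobian}
On $\fO_B^{\cl}$, the section $\sigma$ lies in the ideal of $mb\times mb$ minors of $d\mathbf f$.
\end{lemma}

\begin{proof}
This ideal is the zeroth Fitting ideal of the obstruction sheaf $\coker(d\mathbf f)$. The tangent complex of $\fO$ relative to the smooth stack of twisted curves with $F$ is $\bigoplus_jR\pi_*[\cO\xrightarrow{s_j}N_j]$, with $\cO$ in degree $-1$. So the obstruction sheaf is a quotient of $\bigoplus_j\coker(R^1\pi_*\cO\to R^1\pi_*N_j)$. Through the inclusion $F^{-1}=\cO(-Z)\subset\cO$, this is in turn a quotient of $\bigoplus_j\coker(W_0\to W_j)$. The last module has Fitting ideal $(\sigma)$, and Fitting ideals increase under quotients.
\end{proof}

\section{Isolating the main component}\label{main component}

Let $\iota:\fZ\to\fO$ be the normalisation of the reduced closure of $\{\sigma\neq0\}$. By Lemma \ref{basic}, $\fL$ is the normalisation of the closure of $\fB^\circ$ in $\fK^{\cl}$. Hence $\epsilon\iota=\rho\kappa$ for a proper quasi-finite map
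$$\kappa:\fZ\to\fL,$$
which is an isomorphism over $\fB^\circ$. We first compare $\fO$ with $\fZ$, and then $\fZ$ with $\fL$.

\subsection{Uniform nilpotence}

\begin{lemma}\label{algebra}
Let $P$ be a smooth affine variety and $\fa=(f_1,\dots,f_q)$ an ideal, with $q\geq1$. Let $\sigma$ be a function which lies, modulo $\fa$, in the ideal of $q\times q$ minors of the Jacobian matrix. Let $Y$ be the reduced closure of $V(\fa)\setminus V(\sigma)$ and $\widetilde Y$ its normalisation. Then $\sigma^2$ annihilates every cohomology module of
$$\cone\big(\Kos(f_1,\dots,f_q)\to\cO_{\widetilde Y}\big).$$
\end{lemma}

\begin{proof}
The modules in question are the higher Koszul homology modules, $I_Y/\fa$, and $\cO_{\widetilde Y}/\cO_Y$. All are killed by $\fa$. So, after shrinking $P$, we may assume that $\fa\neq0$ and
$$\sigma\cdot\mathrm{vol}=df_1\wedge\cdots\wedge df_q\wedge\omega$$
for a volume form $\mathrm{vol}$ and a regular form $\omega$.

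Take a log resolution $\mu:P'\to P$ with $\fa\cO_{P'}=\cO(-E)$, and let $\cJ(\fa^l)=\mu_*\cO(K_{P'/P}-lE)$ be the multiplier ideals. Let $\Delta=\{x=0\}$ be a component of $E$, of multiplicity $a\geq1$. At its generic point $f_i=x^ag_i$, so $df_i=x^a(dg_i+ag_i\,dx/x)$. Wedging these forms gives
\begin{equation}\label{order}
\ord_\Delta(\sigma)+\ord_\Delta(K_{P'/P})\geq qa-1 .
\end{equation}
In particular $\sigma\in\cJ(\fa^{q-1})$.

The Skoda complex is the subcomplex of the Koszul complex with terms $\bigwedge^i\C^q\otimes\cJ(\fa^{q-i})$, for $0\leq i\leq q$. It is exact \cite[Theorem 9.6.36]{Laz04}; in particular $\cJ(\fa^q)\subseteq\fa$. If $z$ is a Koszul cycle of degree $i\geq1$, then $\sigma z$ is a cycle of the Skoda complex, and so a boundary. Thus $\sigma$ kills the higher Koszul homology.

If $h\in I_Y$, then $h\sigma$ vanishes on the set $V(\fa)$, and so along every $\Delta$. Then \eqref{order} gives $h\sigma^2\in\cJ(\fa^q)\subseteq\fa$.

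Finally, $Y$ is empty or reduced of pure codimension $q$, and $\sigma|_Y$ lies in its Jacobian ideal. The Jacobian ideal of a reduced equidimensional affine $\C$-algebra multiplies the normalisation into the algebra. This is the Lipman--Sathaye theorem \cite{LS81}, in the form for reduced rings of \cite{Hoc02}, applied to general Noether normalisations. So $\sigma$ kills $\cO_{\widetilde Y}/\cO_Y$.
\end{proof}

\begin{proposition}\label{nilpotent}
Let $\cQ=\cone(\cO_\fO\to\iota_*\cO_\fZ)$ and $\nu=2mb+4$. Then $\sigma^\nu:\cQ\to\cQ\otimes\Theta^\nu$ is zero in the derived category of $\fO$.
\end{proposition}

\begin{proof}
By Construction \ref{chart}, the cohomology of $\cQ$ lies in degrees $[-mb-1,0]$. Normalisation commutes with smooth base change, so Lemmas \ref{jacobian} and \ref{algebra} show that $\sigma^2$ is zero on each cohomology sheaf. By induction on $i$, the map $\sigma^{2i}$ factors through $\tau_{\leq-i}\cQ\otimes\Theta^{2i}$. This truncation vanishes for $i=mb+2$.
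\end{proof}

\subsection{Small twists on the main component}

\begin{proposition}\label{small twist}
There is a constant $c_1$, independent of $r$, such that
$$\sigma^k:\cO_\fL\to\kappa_*\iota^*\Theta^k$$
is an isomorphism whenever $k\geq0$ and $r>c_1k$.
\end{proposition}

\begin{proof}
There are no higher direct images, as $\kappa$ is proper, quasi-finite and of Deligne--Mumford type. Fix a smooth cover of $\fL$ by a normal affine scheme $S$ of finite type, and let $S^\circ$ be the preimage of $\fB^\circ$. Let $\Delta$ be one of the finitely many prime divisors in $S\setminus S^\circ$, and $\varpi$ a uniformiser of $\cO_{S,\Delta}$. On the curve over $\cO_{S,\Delta}$ the sections $u_j$ are invertible on the generic fibre. So $\varpi^h/u_j$ is regular for some $h\geq1$. Choose one $h$ for all $\Delta$ and $j$, and put $c_1=mbh$.

As $\kappa$ is proper, $\Spec\cO_{S,\Delta}\to\fL$ lifts to $\fZ$ after passing to an extension $T$ of discrete valuation rings. We may suppose that $\varpi^{1/r}\in T$, and we normalise the valuation by $\val(\varpi)=1$. The twisted curve over $T$ is normal, and the $r$th power of $\varpi^{h/r}/s_j$ is regular. So $\varpi^{h/r}/s_j$ is itself regular, which means that $\varpi^{h/r}$ kills $\coker(s_j)$. Lemma \ref{sigma}(2) gives
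$$\val(\sigma)\leq c_1/r .$$

The stack $\fZ\times_\fL S$ is reduced and contains $S^\circ$ as a dense open subset. A local section of $\kappa_*\iota^*\Theta^k$ is therefore of the form $a\sigma^k$, for a unique rational function $a$ on $S$ with no poles in $S^\circ$. Regularity over $T$ gives $\ord_\Delta(a)\geq-kc_1/r>-1$. This order is an integer, so $a$ has no pole along any $\Delta$. By normality $a$ is regular.
\end{proof}

\subsection{The comparison for normal crossings pairs}

For $r>c_1k$, restriction to $\fZ$ followed by division by $\sigma^k$ defines the \textbf{comparison map}
$$\alpha_k:\epsilon_*\Theta^k\to\rho_*\kappa_*\iota^*\Theta^k\cong\rho_*\cO_\fL .$$
It satisfies $\alpha_{k+1}\sigma=\alpha_k$ whenever both sides are defined. By Lemmas \ref{cartesian} and \ref{basic}, it pulls back to a map $\alpha_k:\epsilon_*\Theta^k\to\rho_*\cO_{\Log}$ on $\K$.

\begin{theorem}\label{snc theorem}
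There is a constant $c$ such that, for $k\geq\nu$ and $r>ck$, the map $\alpha_k$ has a right inverse. For every cohomological functor $\mathsf H$ on the derived category of $\K$, it induces an isomorphism
$$\im\Big(\sigma^\nu:\mathsf H(\epsilon_*\Theta^k)\to\mathsf H(\epsilon_*\Theta^{k+\nu})\Big)\cong\mathsf H(\rho_*\cO_{\Log}).$$
More precisely, $\mathsf H(\alpha_k)$ is surjective and has the same kernel as $\mathsf H(\sigma^\nu)$.
\end{theorem}

\begin{proof}
Take $c$ to be at least $2c_1$, $d$ and all $c_{ij}$. Let $G_l$ be the pullback to $\K$ of $\epsilon_*(\cQ\otimes\Theta^l)$. For $0\leq l\leq k+\nu$ there are exact triangles
$$G_l[-1]\to\epsilon_*\Theta^l\xrightarrow{\ \alpha_l\ }\rho_*\cO_{\Log}\xrightarrow{\ \partial_l\ }G_l .$$
Multiplication by $\sigma$ maps each triangle to the next, acting as the identity on $\rho_*\cO_{\Log}$. By Proposition \ref{nilpotent}, $\sigma^\nu:G_l\to G_{l+\nu}$ is zero. Hence $\partial_k=\sigma^\nu\partial_{k-\nu}=0$, and $\alpha_k$ has a right inverse.

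The kernel of $\mathsf H(\alpha_k)$ is the image of $\mathsf H(G_k[-1])$, so it is killed by $\sigma^\nu$. The opposite inclusion of kernels follows from $\alpha_k=\alpha_{k+\nu}\sigma^\nu$.
\end{proof}

Theorem \ref{B} is the case $\mathsf H=H^i(\K,\cE\otimes-)$, by the projection formula.

\section{Smooth pairs}\label{smooth pairs}

In this section $m=1$, and we drop the index $j$.

\subsection{Roadmap}

By Theorem \ref{snc theorem}, it is enough to prove that $\sigma:\epsilon_*\Theta^{k-1}\to\epsilon_*\Theta^k$ is an isomorphism for $0\ll k\ll r$. This is a local statement along $\{\sigma=0\}$.

\textbf{Step 1: Automorphisms.} To certain sets $U$ of components of the curve we attach an action of $\mu_r$. It moves only an explicit set $S_U$ of local coordinates, and acts non-trivially on $\Theta$.

\textbf{Step 2: A tropical estimate.} We show that every arc in $\{\sigma=0\}$ is close to the fixed locus of one of these actions. The bound is independent of $r$.

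\textbf{Step 3: Weights.} We deduce that the cone of $\sigma$ is built from complexes with bounded weights. A twist by $\Theta^k$ moves all these weights away from $0$ modulo $r$.

\subsection{The local model and its automorphisms}

Work in a chart of Construction \ref{chart}. Fix a closed point $o=(\cC,N,s)$ of $\fO_B$ with $\sigma(o)=0$. Let $\Gamma$ be the dual graph of $\cC$. It has at most $\delta/2$ vertices, and so at most $b$ edges. Write $t_e$ for the order of the isotropy group at the node $e$. By faithfulness, the age of $N$ on either branch has denominator $t_e$.

The stabiliser $G$ of $o$ is the finite group of automorphisms of $(\cC,N,s)$ inducing the identity on $(C,M)$. It acts on the completed local ring $R$ of an \'etale chart of $P$ at $o$. The map $\fP_r\to\fP\times_\fM\fM^{\mathrm{tw}}$ is \'etale, and $\fM^{\mathrm{tw}}\to\fM$ extracts $t_e$th roots of the smoothing parameters \cite{Ols07}. So $R$ is topologically generated over the completed local ring of $B$ by the following functions:
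\begin{itemize}
\item a $t_e$th root $w_e$ of the smoothing parameter of each node $e$;
\item the coordinates $\eta_i=s(z_i)$, taken in generators of $N|_{z_i}$ whose $r$th powers come from $B$.
\end{itemize}
These are eigenvectors for $G$. The $w_e$, together with those $\eta_i$ which vanish at $o$, are part of a regular system of parameters. We extend $\sigma$ to a $G$-invariant section of $\Theta$ over $R$.

\begin{definition}\label{admissible}
For a set $U$ of vertices, let $\cC_U$ be the corresponding subcurve and $\partial U$ the set of edges joining $U$ to its complement. For $e\in\partial U$, let $\theta_e=a_e/t_e$ be the age of $N$ on the branch \emph{outside} $\cC_U$. We call $U$ \textbf{admissible} if it is non-empty, $s$ vanishes on $\cC_U$, and
$$0<\theta_e\leq d/r\quad\text{for all }e\in\partial U.$$
In this case put $S_U:=\{w_e:e\in\partial U\}\cup\{\eta_i:z_i\in\cC_U\}$.
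\end{definition}

For admissible $U$ and $e\in\partial U$, the number $r\theta_e$ is an integer between $1$ and $d$, and $a_e$ divides it.

\begin{lemma}\label{automorphisms}
For admissible $U$ there is a homomorphism $\gamma_U:\mu_r\to G$ with the following properties. Here weights are integers, read modulo $r$.
\begin{enumerate}
\item It acts trivially on $R/(S_U)$.
\item Its weights on all $w_e$, all $\eta_i$, and the fibre $W|_o$ are at most $d!$ in absolute value.
\item Its weight on $\Theta|_o$ is $\pm d!\,b_U$, for an integer $b_U$ with $1\leq b_U\leq b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\zeta\in\mu_r$. Away from the nodes in $\partial U$, we let $\zeta$ fix the curve, multiply $N$ by $\zeta^{d!}$ over $\cC_U$, and fix $N$ elsewhere. We extend this across $e\in\partial U$ by a ghost automorphism \cite[Section 7]{ACV03}.

Write the node as $[\{xy=0\}/\mu_{t_e}]$, with $y$ the coordinate on $\cC_U$. Choose a local generator $\mathbf n$ of $N$ such that the invariant sections are generated by $x^{a_e}\mathbf n$ and $y^{t_e-a_e}\mathbf n$. Put $\zeta_e=\zeta^{-d!/a_e}$. Then $\zeta_e^{t_e}=1$, because $r\theta_e$ divides $d!$. The automorphism
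$$(x,y,\mathbf n)\mapsto(x,\zeta_ey,\mathbf n)$$
fixes the first generator and multiplies the second by $\zeta^{d!}$, as required. The resulting global automorphism fixes $C$, $M$ and $s$. This defines $\gamma_U$.

On the smoothing $xy=w_e$ it multiplies $w_e$ by $\zeta_e$. It has weight $\pm d!$ on $\eta_i$ for $z_i\in\cC_U$, and fixes all other generators of $R$. This proves (1), and (2) for the coordinates.

The ages at $\partial U$ are non-zero, so $W|_o=H^1(N\otimes F^{-1})$ is the direct sum of the corresponding groups for $\cC_U$ and for the complementary subcurve. The weights on these summands are $\pm d!$ and $0$, and the weight on $W_0$ is $0$. Let $b_U\leq b$ be the dimension of the first summand. By Riemann--Roch,
$$b_U\geq\deg F|_{\cC_U}-\deg N|_{\cC_U}-\chi(\cO_{\cC_U})\geq2|U|-d/r-|U|>0.$$
This proves the rest of (2), and (3).
\end{proof}

\subsection{A tropical estimate}

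\begin{lemma}\label{tropical}
Let $\Bbbk\supseteq\C$ be an algebraically closed field and $R\to T=\Bbbk[[\varpi]]$ a local homomorphism. Suppose that $\mathbf f$ and $\sigma$ vanish modulo $\varpi^\lambda$, with $\lambda\geq1$. Then there is an admissible $U$ such that every element of $S_U$ has valuation at least $\lambda/(b\delta d)$.
\end{lemma}

\begin{proof}
The statement depends only on the homomorphism modulo $\varpi^\lambda$, so we may assume that no $w_e$ maps to $0$. We obtain a twisted curve $\cC_T$ with smooth generic fibre, a line bundle $N$ on it, and a section $s$ of $N$ defined modulo $\varpi^\lambda$. For $l\gg0$ we can lift $s$ to a non-zero section $\tilde s$ of $N(lZ)$ on $\cC_T$. Locally, $\tilde s$ is a regular section of $N$ plus $\varpi^\lambda$ times a section of $N(lZ)$.

\emph{The tropical function.} Let $h_v\geq0$ be the order of $\tilde s$ along the component $\cC_v$, and let $s_v$ be the rational section of $N|_{\cC_v}$ induced by $\varpi^{-h_v}\tilde s$. At a node $xy=w_e$, with age $\theta$ on the $x$-branch, expand $\tilde s$ as a Laurent series $\sum_i\psi_ix^i\mathbf n$. Here $i/t_e\in\theta+\Z$, the $\psi_i$ lie in $T$, and $w_e^{-i}$ divides $\psi_i$ for $i<0$. Give the edge $e$ length $\ell_e=t_e\val(w_e)$, and define
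$$h(\xi)=\min_i\big(\val(\psi_i)+i\xi/t_e\big),\qquad0\leq\xi\leq\ell_e .$$
This function is concave and piecewise linear, with slopes in $\theta+\Z$. At an endpoint $v$ its value is $h_v$, and its outgoing slope is $1/t_e$ times the order of $s_v$ at the node. By concavity, the two outgoing slopes of an edge have non-negative sum.

If $h_v<\lambda$, then $s_v$ has no poles away from the nodes. Hence
\begin{equation}\label{balancing}
\sum(\text{outgoing slopes of $h$ at $v$})\leq\deg N|_{\cC_v},
\end{equation}
with equality exactly when $s_v$ has no zeros away from the nodes.

\emph{Some vertex is high.} We claim that $h_{\max}:=\max_vh_v$ is at least $\lambda/b$. We may assume that $h_{\max}<\lambda$. Sum \eqref{balancing} over all vertices. The left side is non-negative and the right side is $0$. Therefore $h$ is linear on each edge, and the $s_v$ have no zeros away from the nodes.

It follows that $s$ is $\varpi^{h_v}$ times a generator near each smooth point of the special fibre lying on $\cC_v$. Near a node, one term $\psi_ix^i\mathbf n$ attains the minimum along the whole edge, so $\tilde s$ is a unit times this term. The monomial $\psi_ix^i$ divides $\varpi^{h_{\max}}$, since its orders along both branches are at most $h_{\max}$. Thus $\varpi^{h_{\max}}$ kills $\coker(s)$. By Lemma \ref{sigma}(2), $\sigma$ divides $\varpi^{bh_{\max}}$ in $T/\varpi^\lambda$. Since $\sigma=0$ in this ring, the claim follows.

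\emph{Cutting at a gap.} There are at most $\delta/2$ vertices. So $(0,\lambda/b)$ contains an open interval of length at least $\lambda/(b\delta)$ which contains no $h_v$. Let $U$ be the set of vertices lying above this interval. It is non-empty by the claim, and the section at $o$ vanishes on $\cC_U$. For $z_i\in\cC_v$ with $v\in U$ we have
$$\val(\eta_i)\geq\min(h_v,\lambda)\geq\lambda/(b\delta).$$

Now sum \eqref{balancing} over $v\notin U$. The right side is at most $d/r$ by \eqref{degree bound}. An edge with both ends outside $U$ contributes a non-negative amount to the left side. An edge $e\in\partial U$ contributes its initial slope, which is positive because $h$ is concave and is larger at the other end. Each of these initial slopes therefore lies in $(0,d/r]$. It is congruent to $\theta_e$ modulo $\Z$, so it equals $\theta_e$. This proves that $U$ is admissible.

By concavity again, the increase of $h$ along $e\in\partial U$ is at most $\theta_e\ell_e$. Hence
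$$d\cdot\val(w_e)\geq a_e\val(w_e)=\theta_e\ell_e\geq\lambda/(b\delta).\qedhere$$
\end{proof}

Let $\mathcal M$ be the finite collection of monomials
$$\Big(\prod_{U\text{ admissible}}x_U\Big)^{b(b+1)\delta d},$$
indexed by the choices of one element $x_U\in S_U$ for each admissible $U$. The sum of their degrees is at most
$$A:=(b+\delta)^{2^\delta}\,2^\delta\,b(b+1)\delta d,$$
which is independent of $r$ and $o$.

\begin{corollary}\label{monomials}
Every monomial in $\mathcal M$ lies in the ideal $(\mathbf f,\sigma)\subset R$.
\end{corollary}

\begin{proof}
By Lemma \ref{tropical} and the valuative criterion \cite[Theorem 6.8.3]{HS06}, the element $(\prod x_U)^{b\delta d}$ is integral over $(\mathbf f,\sigma)$. The Brian\c{c}on--Skoda theorem \cite{LS81} states that if an element of a regular local ring is integral over an ideal with $q$ generators, then its $q$th power lies in the ideal. Apply this with $q=b+1$.
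\end{proof}

\subsection{Weights}

\begin{proposition}\label{window}
If $k>A+2b$ and $r\geq d!\,(b+1)k$, then $\sigma:\epsilon_*\Theta^{k-1}\to\epsilon_*\Theta^k$ is an isomorphism on $\fK$.
\end{proposition}

\begin{proof}
We must show that $\epsilon_*$ kills each cohomology sheaf of $\cone(\sigma:\Theta^{k-1}\to\Theta^k)$. Over a chart $B$, the map $\epsilon$ factors through the coarse space of $\fO_B^{\cl}$. So it suffices to show that, at each closed point $o$ with $\sigma(o)=0$, the completed stalk has no $G$-invariants. The completed cone is $\cG\otimes\Theta^k$, where $\cG$ is the equivariant Koszul complex over $R$ of the section $(\mathbf f,\sigma)$ of $W\oplus\Theta$.

Call an equivariant complex \emph{negligible} if its tensor product with $\Theta^k$ has no invariant cohomology. Negligible complexes are closed under extensions and direct summands. For an eigenvector $x\in R$ with character $\chi_x$, write $\Kos(x)=[R\otimes\chi_x\xrightarrow{x}R]$.

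By Corollary \ref{monomials}, multiplication by any $\mathsf m\in\mathcal M$ is null-homotopic on $\cG$. The homotopy can be made equivariant by averaging. Hence $\cG$ is a direct summand of
$$\cG\otimes\bigotimes_{\mathsf m\in\mathcal M}\Kos(\mathsf m).$$
There are exact triangles $\Kos(x')\otimes\chi_x\to\Kos(xx')\to\Kos(x)$. So the last complex is an iterated extension of complexes
\begin{equation}\label{piece}
\cG\otimes\chi\otimes\bigotimes_{\mathsf m\in\mathcal M}\Kos(x_{\mathsf m}).
\end{equation}
Here $x_{\mathsf m}$ is one of the variables dividing $\mathsf m$, and $\chi$ is a product of at most $A-|\mathcal M|$ characters of variables. We show that each complex \eqref{piece} is negligible.

The set $\{x_{\mathsf m}\}$ contains $S_U$ for some admissible $U$. Otherwise we could choose, for every $U$, an element $x_U\in S_U$ outside this set. The monomial $\mathsf m$ built from these choices would then not be divisible by $x_{\mathsf m}$.

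Fix such a $U$. As $S_U$ is a regular sequence, we may replace the corresponding Koszul factors by $R/(S_U)$. So \eqref{piece} is quasi-isomorphic to a complex of finite free $R/(S_U)$-modules. By Lemma \ref{automorphisms}(1), $\gamma_U$ acts trivially on this ring, and the weights of the complex are those of its closed fibre. By parts (2) and (3) of the same lemma, the terms of $\cG$ contribute weights of absolute value at most $2b\cdot d!$. The character $\chi$ and the remaining Koszul factors together contribute at most $A\cdot d!$. After twisting by $\Theta^k$, every weight therefore has absolute value between
$$d!\,(k-2b-A)>0\qquad\text{and}\qquad d!\,(kb+2b+A)<r.$$
No weight is divisible by $r$. So there are no $\mu_r$-invariants, and hence no $G$-invariants.
\end{proof}

\subsection{Putting it all together}

\begin{theorem}\label{smooth theorem}
Let $D$ be smooth and $k_0=\max(\nu,A+2b)$. There is a constant $c$ such that
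$$\alpha_k:\epsilon_*\Theta^k\to\rho_*\cO_{\Log}$$
is an isomorphism for all $k\geq k_0$ and $r>ck$.
\end{theorem}

\begin{proof}
Enlarge the constant of Theorem \ref{snc theorem} so that $c\geq2\,d!\,(b+1)$. Proposition \ref{window} then applies at the levels $k+1,\dots,k+\nu$. After pulling back to $\K$, it shows that $\sigma^\nu:\epsilon_*\Theta^k\to\epsilon_*\Theta^{k+\nu}$ is an isomorphism. Now apply Theorem \ref{snc theorem} to the cohomology sheaf functors. On each of them $\alpha_k$ is surjective with zero kernel.
\end{proof}

\begin{remark}
In degree $0$ the theorem is a statement about classical moduli spaces. For $r>2ck$, define a product on $\epsilon^{\cl}_*\Theta^k$ by multiplying two sections and applying the inverse of $\sigma^k:\epsilon^{\cl}_*\Theta^k\to\epsilon^{\cl}_*\Theta^{2k}$. The comparison maps are multiplicative by construction, so
$$\Log^{\cl}\cong\Spec_{\K^{\cl}}\big(\epsilon^{\cl}_*\Theta^k\big).$$
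Thus the stack of logarithmic maps to a smooth pair can be constructed from twisted maps in any genus.
\end{remark}

\section{Virtual classes}\label{virtual classes}

The space $\Orb$ is quasi-smooth, and $\Log$ is quasi-smooth over the classical stack $\fL'$. So each structure sheaf has finitely many non-zero cohomology sheaves. Their alternating sum is a class $\cO^{\vir}$ in the Grothendieck group $G_0$ of coherent sheaves on the truncation. By deformation to the normal cone \cite[Section 6]{Kha22}, it is the virtual structure sheaf defined by the obstruction theory, as in \cite{Lee04,CHL23}.

\begin{corollary}\label{virtual smooth}
In the setting of Theorem \ref{smooth theorem}, we have
$$\epsilon_*(\cO^{\vir}_{\Orb}\otimes\Theta^k)=\rho_*\cO^{\vir}_{\Log}\in G_0(\K^{\cl}).$$
Hence, for every $\cE\in K^0(\K^{\cl})$,
$$\chi\big(\Log,\cO^{\vir}\otimes\cE\big)=\chi\big(\Orb,\cO^{\vir}\otimes\Theta^k\otimes\cE\big).$$
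\end{corollary}

\begin{proof}
Take alternating sums of cohomology sheaves in Theorem \ref{smooth theorem}, using that $\epsilon_*$ and $\rho_*$ are exact. Then apply the projection formula.
\end{proof}

\begin{corollary}\label{virtual snc}
In the setting of Theorem \ref{snc theorem}, we have
$$\rho_*\cO^{\vir}_{\Log}=\sum_i(-1)^i\Big[\epsilon_*\im\big(\sigma^\nu:\cH^i\otimes\Theta^k\to\cH^i\otimes\Theta^{k+\nu}\big)\Big]\in G_0(\K^{\cl}).$$
The Riemann--Roch map $\tau:G_0(\K^{\cl})\to A_*(\K^{\cl})_{\mathbb Q}$ sends this class to $\rho_*[\Log]^{\vir}$ plus terms of lower dimension.
\end{corollary}

\begin{proof}
The formula is Theorem \ref{snc theorem} for the cohomology sheaf functors, together with exactness of $\epsilon_*$.

The stack $\K^{\cl}$ is a quotient stack, and $\tau$ is the equivariant Riemann--Roch map of \cite{EG00}. It commutes with the representable proper map $\rho$, so we may compute on $\Log^{\cl}$. Choose a resolution $[E_0\to E_1]$ of $R\pi_*f^*T_X(-\log D)$ by vector bundles. The obstruction theory gives a pure-dimensional cone $\mathfrak c\subset E_1$, with $\cO^{\vir}=0^*[\cO_{\mathfrak c}]$ and $[\Log]^{\vir}=0^![\mathfrak c]$. Then
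$$\tau(\cO^{\vir})=\mathrm{td}(E_1)^{-1}\cap0^!\tau(\cO_{\mathfrak c}),$$
and $\tau(\cO_{\mathfrak c})$ is $[\mathfrak c]$ plus terms of lower dimension.
\end{proof}

\section{Geometric examples}

The first example shows that the level in Theorem \ref{A} must be bounded on both sides.

\begin{example}
We take Maulik's example \cite[Section 1.7]{ACW17}, whose components are also described in \cite{Cru25}. Let $E$ be an elliptic curve, $X=E\times\mathbb P^1$ and $D=E\times\{0,\infty\}$. Consider unmarked genus $1$ maps in the class of $E$. The classical logarithmic space is $\mathbb P^1$, with trivial obstruction bundle of rank $1$, so its virtual structure sheaf is $0$.

The classical orbifold space is the disjoint union of the root stack $\mathbb P^1_{r,r}$ and $2(r^2-1)$ unobstructed copies of $B\mu_r$. The latter correspond to non-trivial $r$-torsion line bundles on $E$, over $0$ and over $\infty$. Here $b=\delta$.

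Let $\cL=\cO(\frac1r0+\frac1r\infty)$ on $\mathbb P^1_{r,r}$. On this component the obstruction bundle is $\cL$, and $\Theta=\cL^\delta$. Since $\chi(\cL^a)=2\lfloor a/r\rfloor+1$, the component contributes $\chi(\cL^{k\delta})-\chi(\cL^{k\delta-1})$, which is $2$ if $r$ divides $k\delta$ and $0$ otherwise. On each $B\mu_r$ the bundle $\Theta^k$ has weight $k\delta$. Altogether
$$\chi\big(\Orb,\cO^{\vir}\otimes\Theta^k\big)=\begin{cases}2r^2&\text{if }r\mid k\delta,\\0&\text{otherwise.}\end{cases}$$
So the untwisted invariant is $2r^2$. For $0<k<r/\delta$ we obtain the logarithmic value $0$, and the discrepancy returns at $k=r$.
\end{example}

The second example shows why Theorem \ref{B} involves the image of $\sigma^\nu$. It is an instance of the tropical obstruction found in \cite{NR22}.

\begin{example}\label{two lines}
Let $X=\mathbb P^2$, and let $D_1,D_2$ be lines meeting at a point $q$. Consider a genus $0$ stable map of degree $3$ with three components:
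\begin{itemize}
\item $C_1$ is a general line through $q$.
\item $C_2$ is a smooth conic tangent to $D_2$ at $q$. Its other intersection with $D_1$ is marked, with contact orders $(1,0)$.
\item $C_0$ is contracted to $q$ and joins $C_1$ to $C_2$. It has two markings, with contact orders $(2,0)$ and $(0,3)$.
\end{itemize}
Balancing forces the slopes $(1,1)$ and $(1,2)$ on the two edges. A logarithmic lift would give positive edge lengths with $\ell_1(1,1)=\ell_2(1,2)$. So the map is not in the image of $\rho$.

On the other hand it has a twisted lift for every large $r$. Give both nodes $q_1,q_2$ isotropy $\mu_r$. On $(\cC_1,\cC_0,\cC_2)$ take
$$N_1=\big(\cO(q_1),\cO(-q_1-q_2),\cO(q_2)\big),\qquad N_2=\big(\cO(q_1),\cO(-q_1-2q_2),\cO(2q_2)\big),$$
with suitably scaled canonical sections on $\cC_1$ and $\cC_2$, and zero sections on $\cC_0$. An automorphism of this lift over the stable map is trivial on $N_1$ and $N_2$ over $\cC_1$ and $\cC_2$. If its ghost parameters are $\zeta_1^{-1}$ and $\zeta_2^{-1}$, it scales $(N_1,N_2)$ over $\cC_0$ by $(\zeta_1,\zeta_1)=(\zeta_2,\zeta_2^2)$. So it is trivial.

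The pushforward under $\epsilon$ of any line bundle is therefore non-zero at this stable map, while $\rho_*\cO_{\Log}$ vanishes there. In Theorem \ref{B}, this contribution is removed by $\sigma^\nu$.
\end{example}

\end{document}
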